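# Calabi–Yau threefolds of degree 18 and 19 in $\mathbb P^6$ via scrolls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbb P^6$ contains smooth simply connected Calabi–Yau threefolds of degree 18 and of degree 19, both of Picard number one. The largest degree known so far was 17, and the second example disproves a conjecture of G. and M. Kapustka. We also embed in $\mathbb P^6$ an irregular threefold of degree 21 with trivial canonical bundle.

0. Introduction
1. Review
2. Scrolls
3. Smoothing
4. Degree 18
5. Degree 19
6. Degree 21

A. Appendix

References

## 0. Introduction

The classification of smooth Calabi–Yau threefolds in $\mathbb P^6$ is a problem posed by Okonek, cf. [KK1]. By Walter's theorem [W] these threefolds are Pfaffian degeneracy loci, and Tonoli [T] used this to construct examples of all degrees from 12 to 17. No higher degree has been found since, while the best upper bound is 34 [Ka]. G. and M. Kapustka obtained a singular threefold of degree 18 [KK3]. They left the smooth case open and conjectured that degrees $\ge 19$ do not occur [KK2]. Their parallel conjecture for canonical surfaces in $\mathbb P^5$ was disproved by Catanese [Ca].

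We show that both 18 and 19 occur (Theorems 4.5 and 5.7). Our threefolds are smoothings of a union of two scrolls which meet along a K3 surface of degree 10. Each scroll is swept out by the lines joining the conjugate points of an involution. Everything is then controlled by the Picard lattice of the surface, and no computer calculation is needed.

The same authors ask whether $\mathbb P^6$ contains smooth irregular threefolds with trivial canonical bundle ([KK1], Remark 2.3). Theorem 6.3 gives one of degree 21.

Section 1 collects what we need about K3 surfaces, together with the smoothing theorem of Kawamata and Namikawa. In section 2 we attach a scroll to an involution and give a criterion for it to be embedded. Section 3 shows that the smoothing can be carried out inside $\mathbb P^6$.

Sections 4 and 5 contain the two main examples, built from scrolls of degrees $9+9$ and $12+7$. Scrolls of degrees 7 and 9 of these types appear in the classification of varieties of small degree [I], [FL].

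Section 6 is independent of the rest. It uses the Heisenberg group of level 4, and is modelled on the abelian and bielliptic surfaces of degree 10 in a $\mathbb P^2$-bundle over an elliptic curve, cf. [S], [ADHPR]. The Appendix lists the short vectors of two quadratic forms.

Two questions remain open.

1. Are there Calabi–Yau threefolds of degree $\ge 20$ in $\mathbb P^6$?
2. Which vector bundles occur in the Pfaffian resolutions of our examples?

**Notation.** We work over $\mathbb C$.

A Calabi–Yau threefold is smooth and projective, with $\omega_X\cong\mathcal O_X$ and $H^1(\mathcal O_X)=0$.

$\mathbb P(V)$ is the bundle of rank one quotients of $V$.

$x\cdot y$ is the intersection number on a K3 surface, and $(m.m')$ the one on a rational surface.

A *root* is a class of square $-2$. We use the same letter for a divisor, its class and its line bundle.

## 1. Review

**(1.1)** Every even lattice of signature $(1,r-1)$ with $r\le 11$ is the Picard lattice of a K3 surface $S$ ([M], 2.9 and 2.11). A given class of positive square which is orthogonal to no root may be assumed to be ample. We use the following standard facts, cf. [Hu].

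(a) A class of square $\ge -2$ and positive degree is effective.

(b) A class of positive square and positive degree is ample if it is positive on all $(-2)$-curves.

(c) Let $y$ be a $(-2)$-curve and let $x\ne y$ be an effective class of square $0$ or $-2$. Then $x+(x\cdot y)y$ is effective.

(d) A primitive nef class $w$ of square $0$ defines an elliptic pencil. If all fibres are integral, an effective root $x$ with $w\cdot x=1$ is a smooth rational curve. Indeed $x$ is a section plus $k$ fibres, and $x^2=-2+2k$.

**(1.2)** Let $M\subset \operatorname{Pic}S$ be a primitive sublattice of rank $<10$ which contains an ample class, and whose form is twice a unimodular one. The map $\mathrm{id}_M\oplus-\mathrm{id}_{M^\perp}$ preserves $H^2(S,\mathbb Z)$. By the Torelli theorem it comes from an antisymplectic involution $\iota$.

The quotient $\pi\colon S\to B$ is smooth with $b_2(B)<10$. So $B$ is rational, and $\pi$ is branched along a smooth curve in $|-2K_B|$. Comparing discriminants gives $\pi^*\operatorname{Pic}B=M$. For $x\in\operatorname{Pic}S$ we have
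$$\det \pi_*\mathcal O(x)=\pi_*x+K_B .$$

**(1.3) Theorem.** ([KN], Theorem 4.2; for this form and the Hodge numbers see [L], §7.) *Let $Z_1,Z_2$ be smooth projective threefolds with $H^1(\mathcal O_{Z_i})=0$, glued along a K3 surface $S$ which is anticanonical in both. Assume that $N_{S/Z_1}\otimes N_{S/Z_2}$ is trivial, and that some ample classes on $Z_1$ and $Z_2$ agree on $S$.*

*Then $Z_1\cup_SZ_2$ is the central fibre of a proper flat family $\mathcal X$ over a disc $\Delta$, with $\mathcal X$ smooth, whose other fibres are Calabi–Yau threefolds. They have*
$$h^{1,1}=b_2(Z_1)+b_2(Z_2)-r-1,\qquad h^{2,1}=21+h^{2,1}(Z_1)+h^{2,1}(Z_2)-r,$$
*where $r$ is the rank of the image of $H^2(Z_1)\oplus H^2(Z_2)$ in $H^2(S)$.*

## 2. Scrolls

**(2.1)** Let $H$ be an ample class on $S$ with $H^2=10$, so that $h^0(H)=7$. For a double cover $\pi\colon S\to B$ as in (1.2), put
$$V=\pi_*\mathcal O(H),\qquad p\colon Y=\mathbb P(V)\to B .$$
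We call the fibres of $p$ *rulings*. The surjection $\pi^*V\to\mathcal O(H)$ embeds $S$ in $Y$, and $S$ cuts each ruling in the corresponding fibre of $\pi$. We denote the tautological class of $Y$ also by $H$. Restriction gives $H^i(Y,H)\cong H^i(S,H)$.

The class $K_Y+S$ is pulled back from $B$ and is trivial on $S$, so it is trivial. Hence
$$S\sim -K_Y=2H-p^*A,\qquad A=\det V+K_B=\pi_*H+2K_B. \tag{2.1.1}$$
Intersecting with $H^2$ we find
$$H^3=5+\tfrac12\,(A.(A-K_B)). \tag{2.1.2}$$

The next proof uses the duality argument of [CFHR].

**(2.2) Lemma.** *Let $|\lambda|$ be a net of curves on $B$ whose preimages in $S$ are reduced. Assume that $H^1(S,H-\pi^*\lambda)=0$, and that every subcurve $\Gamma$ of such a preimage satisfies one of the following:*

*(i) $\pi$ maps $\Gamma$ isomorphically onto a smooth rational curve;*

*(ii) $H\cdot\Gamma\ge\Gamma^2+5$.*

*Then $|H|$ embeds $Y$ in $\mathbb P^6$.*

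*Proof.* Every subscheme of length 2 of $Y$ lies over a subscheme $\xi\subset B$ of length 2. So it suffices to show that $H^0(V)\to H^0(V|_\xi)$ is onto. This is the map $H^0(S,H)\to H^0(Z,H)$, where $Z=\pi^{-1}(\xi)$ has length 4.

Choose a member of the net through $\xi$, and let $D$ be its preimage. By assumption $H^0(S,H)\to H^0(D,H)$ is onto. If the claim fails, then $H^1(D,\mathcal I_{Z,D}(H))\ne0$, and by duality there is a nonzero map $\mathcal I_{Z,D}(H)\to\omega_D$. Let $\Gamma$ be the union of the components on which it is generically nonzero. We get an injection $\mathcal I_{Z\cap\Gamma,\Gamma}(H)\to\omega_\Gamma$ with finite cokernel. Euler characteristics give
$$H\cdot\Gamma\le\Gamma^2+\operatorname{length}(Z\cap\Gamma).$$
This excludes (ii). In case (i) the length is at most 2 and $\Gamma^2=-2$, contradicting the ampleness of $H$. ∎

In our applications $B$ is a del Pezzo surface, so the branch curve is irreducible. The members of $|\lambda|$ will be reduced and will not contain it, so their preimages are reduced.

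**(2.3) Lemma.** *Let $\pi_1,\pi_2$ be two double covers whose scrolls $Y_1,Y_2$ are embedded in $\mathbb P^6=\mathbb P(H^0(S,H))$. Let $\ell$ be a ruling of $Y_1$.*

*(a) If a quadric $Q$ contains $S$ but not $\ell$, then $Q\cap Y_1=S$ as schemes near $\ell$.*

*(b) If $A_2$ is ample and $\pi_1,\pi_2$ have no common fibre, then $\ell\not\subset Y_2$.*

*Proof.* (a) By (2.1.1), $Q$ cuts out $S+p_1^*D$ with $D\in|A_1|$. The point $p_1(\ell)$ is not on $D$.

(b) The scheme $\ell\cap S$ is a fibre of $\pi_1$ and has length 2. If $\ell\subset Y_2$, then (2.1.1) on $Y_2$ gives $2=2-p_2^*A_2\cdot\ell$. So $\ell$ is a ruling of $Y_2$, and $\ell\cap S$ is a common fibre. ∎

## 3. Smoothing

**(3.1) Proposition.** *Let $Y_1,Y_2\subset\mathbb P^6$ be embedded scrolls as in (2.3), with $Y_1\cap Y_2=S$ as schemes. Assume that*
$$T=4H-\pi_1^*A_1-\pi_2^*A_2$$
*is the class of a disjoint union $C$ of $k\ge1$ smooth rational curves. Let $r$ be the rank of the lattice generated by $H$, the two lattices $\pi_i^*\operatorname{Pic}B_i$ and these curves.*

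*Then there is a nondegenerate simply connected Calabi–Yau threefold $X\subset\mathbb P^6$ with*
$$\deg X=\deg Y_1+\deg Y_2,\qquad h^{1,1}=b_2(B_1)+b_2(B_2)+k+1-r,\qquad h^{2,1}=21-r .$$

*Proof.* Let $Z_1$ be the blow-up of $Y_1$ along $C$, and put $Z_2=Y_2$. The strict transform of $S$ is an anticanonical copy of $S$ in $Z_1$. Since $T$ is the class of $N_{S/Y_1}\otimes N_{S/Y_2}$, the normal bundles of $S$ in $Z_1$ and $Z_2$ are dual. For $m\gg0$ the classes $mH+S$ on $Z_1$ and $mH-S$ on $Z_2$ are ample, and they agree on $S$. So (1.3) gives a smoothing $\mathcal X\to\Delta$ of $X_0=Z_1\cup_SZ_2$ with the stated Hodge numbers. We shrink $\Delta$ whenever necessary.

The sequence
$$0\to\mathcal O_{X_0}\to\mathcal O_{Z_1}\oplus\mathcal O_{Z_2}\to\mathcal O_S\to0 \tag{3.1.1}$$
shows that $H^1(\mathcal O_{X_0})=H^2(\mathcal O_{X_0})=0$ and $H^i(X_0,H)\cong H^i(S,H)$. Hence $H$ and its seven sections extend to $\mathcal X$. They define a proper morphism
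$$\Phi\colon\mathcal X\to\mathbb P^6\times\Delta .$$
The class $mH+Z_2$ restricts to the two ample classes above, so it is ample on every fibre $X_t$. For $t\ne0$ it restricts to $mH$. Thus $\Phi$ is finite over $t\ne0$.

Since $Y_1\cap Y_2=S$, the structure sheaf of $Y_1\cup Y_2\subset\mathbb P^6$ is the kernel of $\mathcal O_{Y_1}\oplus\mathcal O_{Y_2}\to\mathcal O_S$. So (3.1.1) gives
$$\Phi_*\mathcal O_{X_0}=\mathcal O_{Y_1\cup Y_2},\qquad R^1\Phi_*\mathcal O_{X_0}=0 .$$
Apply $\Phi_*$ to $0\to\mathcal O_{\mathcal X}\xrightarrow{t}\mathcal O_{\mathcal X}\to\mathcal O_{X_0}\to0$. By Nakayama's lemma $R^1\Phi_*\mathcal O_{\mathcal X}=0$, so $\Phi_*\mathcal O_{\mathcal X}$ reduces modulo $t$ to $\mathcal O_{Y_1\cup Y_2}$. By the same lemma $\mathcal O_{\mathbb P^6\times\Delta}\to\Phi_*\mathcal O_{\mathcal X}$ is onto. Where $\Phi$ is finite, it is therefore a closed embedding. So the complete system $|H|$ embeds $X=X_t$ for $t\neq0$, with degree $\deg Y_1+\deg Y_2$.

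Topologically $X$ is glued from the complements of tubular neighbourhoods of $S$ in $Z_1$ and $Z_2$. As the $Z_i$ are simply connected, both fundamental groups are normally generated by the common meridian of $S$. A fibre of the exceptional divisor of $Z_1$ meets $S$ transversally in one point, so the meridian bounds a disc. By van Kampen's theorem $\pi_1(X)=1$. ∎

## 4. Degree 18

**(4.1)** Consider the even lattice with the following basis and intersection numbers:
$$\begin{array}{c|rrrrr}
 &H&f_1&e_1&f_2&e_2\\ \hline
H&10&5&3&5&3\\
f_1&5&0&2&3&0\\
e_1&3&2&-2&2&1\\
f_2&5&3&2&0&2\\
e_2&3&0&1&2&-2
\end{array}$$
Put $q=f_1-e_2$ and $g_i=H-f_i$. The form $\nu(x)=(H\cdot x)^2-10x^2$ depends only on $x$ modulo $H$, and by A1 it is positive definite there. Its only nonzero values $\le29$ are
$$\nu(\pm q)=24,\qquad\nu(\pm f_i)=25,\qquad\nu(\pm e_i)=29 .$$
So the signature is $(1,4)$, and no root is orthogonal to $H$. Let $S$ be a K3 surface with this Picard lattice and with $H$ ample. In this section degrees are taken with respect to $H$.

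**(4.2) Lemma.** *The integral curves of degree $\le3$ on $S$ are $q,e_1,e_2$. The classes $f_i$ and $g_i$ define elliptic pencils, whose only non-integral fibre is $q+e_2\in|f_1|$. The class*
$$u=2H-f_1-f_2-e_1$$
*defines an elliptic pencil with integral fibres.*

*Proof.* An integral curve of degree $\le3$ has $0<\nu\le29$, so its class is $q$, $e_1$ or $e_2$. These roots have degrees $2,3,3$. They are irreducible, since there is no curve of degree 1.

A nonzero effective class of square 0 has degree $\ge5$, because $\nu\ge24$. By (1.1c) the classes $f_i,g_i$ are therefore nef. A non-integral fibre of degree 5 must be $q+e_1$ or $q+e_2$, and the first has square $-2$.

Finally $u^2=0$, $H\cdot u=7$, and $u$ meets $q,e_1,e_2$ with intersection numbers $2,4,3$. By (1.1c) a curve negative on $u$ would have degree $\le2$, so $u$ is nef. A non-integral fibre would have a component of degree $\le3$ orthogonal to $u$, and there is none. ∎

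By the lemma $2f_i+e_i$ is ample. So (1.2), applied to $\langle f_i,e_i\rangle$, gives a double cover $\pi_i\colon S\to B_i$. Here $B_i=\mathbb F_n$ with $n$ odd, and $n=1$ because $|-2K_{B_i}|$ has a smooth member. If $\varphi$ is a fibre of $\mathbb F_1$ and $\sigma$ its negative section, then $f_i=\pi_i^*\varphi$ and $e_i=\pi_i^*\sigma$. We find
$$\pi_{i*}H=5\sigma+8\varphi,\qquad A_i=\sigma+2\varphi .$$

**(4.3) Proposition.** *$Y_1$ and $Y_2$ are embedded in $\mathbb P^6$ with degree 9.*

*Proof.* We apply (2.2) with $\lambda=\sigma+\varphi$. The class $H-\pi_i^*\lambda=g_i-e_i$ has square $-4$ and degree 2, and it is negative on the nef class $g_i$. So $h^0=h^2=\chi=0$, and hence $h^1=0$.

All components of members of $|\lambda|$ are smooth and rational. If the preimage of such a component splits, its two parts satisfy (i). The remaining subcurves are $\pi_i^*\lambda$, $e_i$, the fibres of $|f_i|$, and, for $i=1$, the curves $e_1+q$ and $e_1+e_2$. For these, $(H\cdot\Gamma,\Gamma^2)$ equals
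$$(8,2),\quad(3,-2),\quad(5,0),\quad(5,-2),\quad(6,-2),$$
so (ii) holds. The degree is given by (2.1.2). ∎

**(4.4) Proposition.** *$Y_1\cap Y_2=S$ as schemes.*

*Proof.* Let $|x|$ be an elliptic pencil whose class is not invariant under the involution of a cover $\pi$. The determinant of $H^0(x)\otimes\mathcal O_B\to\pi_*\mathcal O(x)$ is a nonzero section of $\pi_*x+K_B$. It vanishes exactly at the points whose fibre lies in a member of $|x|$. We use this twice.

First, $\pi_{1*}g_2=2\sigma+3\varphi=-K_{B_1}$. So no fibre of $\pi_1$ lies in a member of $|g_2|$.

Second, $\pi_{2*}f_1+K_{B_2}=\sigma$. A common fibre of $\pi_1$ and $\pi_2$ lies in a member of $|f_1|$, and hence in $\pi_2^{-1}(\sigma)=e_2$. But $\pi_1$ embeds $e_2$, which is one part of the split curve $q+e_2$. So there is no common fibre, and by (2.3b) no ruling of $Y_1$ lies in $Y_2$.

Let $x_0,x_1$ and $y_0,y_1$ be bases of $H^0(f_2)$ and $H^0(g_2)$. The determinant of the matrix of linear forms $(x_iy_j)$ defines a quadric $Q\supset S$ of rank 4, with vertex a plane $\Pi$. It carries two pencils of four-dimensional linear spaces, $P_F$ and $P_G$, which cut out on $S$ the members $F\in|f_2|$ and $G\in|g_2|$. The scroll $Y_2$ is the union of the smooth cubic scrolls $\Sigma_F\subset P_F$ lying over the fibres $\varphi$. In particular $Y_2\subset Q$.

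Fix a ruling $\ell$ of $Y_1$, and put $z=\ell\cap S$. We show that $Y_1\cap Y_2=S$ near $\ell$. If $\ell\not\subset Q$, this is (2.3a). So assume that $\ell\subset Q$.

Choose $x\in H^0(f_2)$ with no zero on $z$. By the first observation $xy_0,xy_1$ form a basis of $H^0(z,H)$, so $\ell$ misses $\Pi$. Hence $\ell$ lies in some $P_F$ or some $P_G$. The latter would give $z\subset G$, so $\ell\subset P_F$.

As $\ell\not\subset\Sigma_F$, some quadric in $P_F$ contains $\Sigma_F$ but not $\ell$. Every smooth cubic scroll lies on exactly three independent quadrics, so this quadric extends to nearby $F$. Now $Q\setminus\Pi$ is open in the $\mathbb P^4$-bundle formed by the $P_F$. We thus obtain a section $s$ of $\mathcal O_Q(2)$ near $\ell$ which vanishes on $Y_2$ but not identically on $\ell$.

The equation of $Q$ restricts on $Y_1$ to the equation of $S$ times a section of $A_1$. Let $D\subset B_1$ be the zero scheme of that section. The ideal of $S$ in $Y_1\cap Q$, twisted by $2H$, is then the line bundle $p_1^*A_1$ on $p_1^{-1}(D)$. It is trivial on $\ell$, and $s$ restricts there to a nonzero constant. So $s$ generates this ideal along $\ell$. ∎

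**(4.5) Theorem.** *There is a simply connected Calabi–Yau threefold of degree 18 in $\mathbb P^6$ with $h^{1,1}=1$ and $h^{2,1}=16$.*

*Proof.* The class $T=4H-2f_1-e_1-2f_2-e_2$ has intersection numbers $14,12,5,10,9$ with $H,f_1,e_1,f_2,e_2$. Hence $T^2=-2$ and $u\cdot T=1$. By (4.2) and (1.1d), $T$ is a smooth rational curve. Apply (3.1) with $k=1$ and $r=5$. ∎

## 5. Degree 19

**(5.1)** Let $M$ be the Picard lattice of a del Pezzo surface of degree 2, with its usual basis $l,\varepsilon_1,\dots,\varepsilon_7$ and form $(\ .\ )$. Put $R=3l-\sum\varepsilon_i$ and $\varepsilon=\varepsilon_7$. On
$$\Lambda=M\oplus\mathbb Zq\oplus\mathbb Zc\oplus\mathbb Zw$$
define a linear map $\Lambda\to M$, $x\mapsto\bar x$, by
$$\bar m=2m\quad(m\in M),\qquad\bar q=R-\varepsilon,\qquad\bar c=2R-l+\varepsilon,\qquad\bar w=2R .$$
We make $\Lambda$ an even lattice by setting
$$x\cdot m=(\bar x.m)\quad(m\in M),\qquad q^2=c^2=-2,\qquad w^2=0,\qquad q\cdot c=q\cdot w=c\cdot w=1 .$$

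We say that $x$ has *type* $(\alpha,\beta,\gamma)$ if $x\equiv\alpha q+\beta c+\gamma w$ modulo $M$. The form
$$N(x,y)=(\bar x.\bar y)-2\,x\cdot y \tag{5.1.1}$$
depends only on the types, and
$$N(x):=N(x,x)=3\alpha^2+4\beta^2+8\gamma^2-2\alpha\beta+4\beta\gamma .$$
By A2 this is positive definite, so $\Lambda$ has signature $(1,10)$.

Write $n(x)=R\cdot x=(R.\bar x)$. Modulo 2 we have $\bar x\equiv\alpha\bar q+\beta\bar c$ and $n(x)\equiv N(x)\equiv\alpha$. If $x^2\ge-2$, the Hodge index inequality in $M$ gives $N(x)\le4+n(x)^2/2$. By A2 such an $x$ has the following possible types, up to sign:
$$\begin{array}{ll}
n=1:&(1,0,0),\\
n=0,\,2:&(0,0,0),\ (0,1,0),\\
n=3:&(1,0,0),\ (1,1,0).
\end{array} \tag{5.1.2}$$

No root $x$ has $n=0$. In the first type we would have $x\in M$ with $(x.x)=-1$ and $(R.x)=0$, although $R$ is characteristic. In the second we would have $(\bar x.\bar x)=0$ and so $\bar x=0$, although $\bar x\equiv\bar c\not\equiv0$ modulo 2.

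Let $S$ be a K3 surface with $\operatorname{Pic}S=\Lambda$ and $R$ ample. By (1.2) the sublattice $M$ gives an involution $\iota$ and a double cover $\pi_1\colon S\to B_1$, with $\operatorname{Pic}B_1=M$ and $\pi_{1*}x=\bar x$.

**(5.2) Lemma.** *$B_1$ is a del Pezzo surface with $-K_{B_1}=R$. The only integral curves on $S$ with $n=1$ are $q$ and $\iota q$.*

*Proof.* The class $R$ is ample on $B_1$, and $(R.R)=(K_{B_1}.K_{B_1})=2$. The number $d=-(K_{B_1}.R)$ is positive and even, and $R$ has sectional genus $2-d/2\ge0$. Genus 0 occurs only on $\mathbb P^2$ and on the Hirzebruch surfaces. So $d=2$, and the Hodge index theorem gives $R=-K_{B_1}$.

Let $x$ be an integral curve with $n=1$. By (5.1.2), $N(x)=3$. Hence $(\bar x.\bar x)=-1$, and $\bar x=\bar q+2m$ with $(R.m)=0$. Both $\bar x-R/2$ and $\bar q-R/2$ lie in the negative definite space $R^\perp$ and have square $-3/2$. So $4(m.m)\ge-6$. As $(m.m)$ is even, $m=0$. Together with the type this gives $x=q$ or $x=\iota q$. ∎

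**(5.3) Lemma.** *$|w|$ is an elliptic pencil with integral fibres, and $c$ is a smooth rational curve.*

*Proof.* By (5.1.1),
$$w\cdot x=n(x)-\beta-4\gamma .$$
By (5.1.2) this is positive on every integral curve with $n\le3$. Since $n(w)=4$ and $w^2=0$, all members of $|w|$ are integral. The statement on $c$ follows from (1.1d). ∎

Now put
$$h=w+q+l-R,\qquad H=h+c .$$
Then $\bar h=R+2l-\varepsilon$ and $\bar H=3R+l$. From (5.1.1) we get
$$h^2=2,\quad H^2=10,\quad H\cdot h=7,\quad H\cdot c=3,\quad H\cdot q=2,\quad H\cdot\iota q=4,\quad H\cdot R=9 .$$

**(5.4) Lemma.** *$h$ and $H$ are ample.*

*Proof.* Since $c$ is irreducible and $H\cdot c>0$, it suffices to treat $h$. Note that $n(h)=7>0$.

The class $2l-\varepsilon$ is nef on $B_1$, of square 3. So $\bar h$ is ample, of square 15. Let $z\in M$ have positive degree. Apply the Hodge index inequality to $R$ and to $2l-\varepsilon$, and use $(R.z)\equiv(z.z)$ modulo 2. This gives
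$$(\bar h.z)\ge3\ \text{ if }(z.z)=0,\qquad(\bar h.z)\ge5\ \text{ if }(z.z)=1. \tag{5.4.1}$$

Suppose that $x$ is a $(-2)$-curve with $h\cdot x\le0$. Put $\mu=N(h,x)=3\alpha+\beta+8\gamma$. Then $0<(\bar h.\bar x)\le\mu$ and $(\bar x.\bar x)=N(x)-4$. As $N(h)=11$, the Hodge index and Cauchy–Schwarz inequalities give
$$15\,(N(x)-4)\le\mu^2\le11\,N(x).$$
Thus $N(x)\le15$, and the table in A2 leaves five types.

* Type $(1,0,0)$, $\mu=3$. The curve $\pi_1(x)$ has class $\bar x$ and square $-1$. So $n=1$, $\bar x=\bar q$ and $(\bar h.\bar x)=5$.
* Type $(0,1,0)$, $\mu=1$. Here $(\bar x.\bar x)=0$, so $(\bar h.\bar x)\ge3$.
* Type $(1,1,0)$, $\mu=4$. Here $(\bar x.\bar x)=1$, so $(\bar h.\bar x)\ge5$.
* Type $(0,0,1)$, $\mu=8$. Here $\bar x=2z$ with $(z.z)=1$, so $(\bar h.\bar x)\ge10$.

Each of these four contradicts $(\bar h.\bar x)\le\mu$.

The last type is $(1,0,1)$, that is, $x=h-z$ with $z\in M$. Put $k=(z.z)$. From $x^2=-2$ we get $(\bar h.z)=k+2$. Hence $h\cdot x=-k$ and $(\bar h.\bar x)=11-2k$, so $0\le k\le5$. The Hodge index inequality $(k+2)^2\ge15k$ now forces $k=0$. Then $(\bar h.z)=2$, contradicting (5.4.1). ∎

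By (1.2) the class $h$ defines a second double cover $\pi_2\colon S\to B_2=\mathbb P^2$. We have $A_1=R+l$ and $\pi_2^*A_2=h$.

**(5.5) Proposition.** *$Y_1$ and $Y_2$ are embedded in $\mathbb P^6$, with degrees 12 and 7.*

*Proof.* The degrees are given by (2.1.2). For $Y_2$ we apply (2.2) to the net of lines. We have $H^1(H-h)=H^1(c)=0$ and $H\cdot h=h^2+5$. A proper subcurve of the preimage of a line satisfies (i).

For $Y_1$ we use the anticanonical net $|R|$. The class $H-R$ has square $-4$ and $H$-degree 1. An effective divisor of $H$-degree 1 is integral and has square $\ge-2$. So $h^0=h^2=\chi=0$, and $H^1(H-R)=0$.

The whole preimage of a member satisfies (ii), since $H\cdot R=9$ and $R^2=4$. A member of $|R|$ is integral or the sum of two exceptional curves. The preimage of an integral member does not split, since by (5.1.2) no integral curve $x$ has $\bar x=R$. By (5.2) the only exceptional curve which splits is $\bar q=R-\varepsilon$. So the proper subcurves are the following:

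* preimages of exceptional curves, with $\Gamma^2=-2$ and $H\cdot\Gamma\ge3$, because $\bar H=3R+l$;
* $q$ and $\iota q$, which satisfy (i);
* $q+\pi_1^*\varepsilon$ and $\iota q+\pi_1^*\varepsilon$, with $\Gamma^2=0$ and $H\cdot\Gamma=5$ and $7$.

So (2.2) applies. ∎

**(5.6) Proposition.** *$Y_1\cap Y_2=S$ as schemes.*

*Proof.* We first show that $\pi_1$ and $\pi_2$ have no common fibre. The common fibres correspond to the points of $B_1$ at which
$$H^0(h)\otimes\mathcal O_{B_1}=\mathcal O^3\longrightarrow W=\pi_{1*}\mathcal O(h)$$
is not onto. A curve of such points would give a curve on $S$ invariant under both involutions. Its class would lie in $M\cap\mathbb Zh=0$. So the degeneracy scheme is finite, and by the Porteous formula its length is $c_1(W)^2-c_2(W)$.

Now $c_1(W)=\bar h-R=2l-\varepsilon$ has square 3 and anticanonical degree 5. Riemann–Roch reads
$$3=\chi(W)=2+\tfrac12(3+5)-c_2(W).$$
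So $c_2(W)=3$, and the scheme is empty. By (2.3b) no ruling of $Y_1$ lies in $Y_2$.

The equation of $c$, multiplied by $H^0(h)$, gives three linear forms. They define a space $\Pi\cong\mathbb P^3$ with $\Pi\cap S=c$ as schemes. The curve $\pi_1(c)$ has class $\bar c$, of arithmetic genus 0, so $\pi_1$ embeds $c$. Hence no ruling of $Y_1$ lies in $\Pi$.

It remains to find enough quadrics through $Y_2$. The equation of $c$ gives a map $\mathcal O(1)\to V_2$ on $\mathbb P^2$. Adding four sections we obtain an exact sequence
$$0\to\mathcal K\to\mathcal O(1)\oplus\mathcal O^4\to V_2\to0$$
whose surjection is bijective on global sections. Thus $H^1(\mathcal K)=0$. Moreover $H^2(\mathcal K(-1))=H^1(V_2(-1))=H^1(S,c)=0$. So $\mathcal K$ is 1-regular, and $\mathcal K(1)$ is globally generated.

The bundle $\mathbb P(\mathcal O(1)\oplus\mathcal O^4)$ is the blow-up of $\mathbb P^6$ along $\Pi$. The sections of $\mathcal K(1)\subset\mathcal O(2)\oplus\mathcal O(1)^4$ are quadrics through $\Pi$, and on the blow-up they cut out $\mathbb P(V_2)$. So their common zero set in $\mathbb P^6$ is $\Pi\cup Y_2$.

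For each ruling $\ell$ of $Y_1$ there is therefore a quadric which contains $Y_2$ but not $\ell$. We conclude by (2.3a). ∎

**(5.7) Theorem.** *There is a simply connected Calabi–Yau threefold of degree 19 in $\mathbb P^6$ with $h^{1,1}=1$ and $h^{2,1}=10$.*

*Proof.* We have $T=4H-(R+l)-h=C_1+C_2$, where
$$C_1=2H-l-q,\qquad C_2=H+c+q-R .$$
Their invariants are
$$\begin{array}{c|ccccc}
x&\text{type}&\bar x&(\bar x.\bar x)&N&n\\ \hline
C_1&(1,2,2)&5R+\varepsilon&59&63&11\\
C_2&(2,2,1)&4R&32&36&8
\end{array}$$
so both are effective roots. Since $w\cdot C_1=11-2-8=1$, the class $C_1$ is a smooth rational curve by (5.3) and (1.1d).

By (5.1.1) we have
$$C_2\cdot x=2\,(n(x)-\alpha-2\beta-3\gamma)$$
for all $x$. If $C_2$ were not integral, some $(-2)$-curve $x\ne C_2$ would have $C_2\cdot x<0$, and hence $C_2\cdot x\le-2$. By (1.1c) we would get $8-2n(x)>0$, that is, $n(x)\le3$. But for the types in (5.1.2) the formula gives $C_2\cdot x\ge0$. So $C_2$ is a smooth rational curve as well.

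The same formula gives $C_1\cdot C_2=0$, so the two curves are disjoint. Finally $M$, $h$, $H$ and $C_1$ generate $\Lambda$. Apply (3.1) with $k=2$ and $r=11$. ∎

## 6. Degree 21

**(6.1)** Let $G=(\mathbb Z/4)^2$ act on $\mathbb P^3$ through the Schrödinger representation, with generators $x_j\mapsto x_{j+1}$ and $x_j\mapsto i^jx_j$. Both generators have determinant $-1$, and both change the signs of
$$F_1=(x_0^2-x_2^2)(x_1^2-x_3^2),\qquad F_2=x_0x_2(x_0^2+x_2^2)-x_1x_3(x_1^2+x_3^2).$$
The quartic $F_2$ is smooth. So a general member $S$ of the pencil $\langle F_1,F_2\rangle$ is a K3 surface, and $G$ preserves its holomorphic 2-form.

Identify $G$ with the 4-torsion of an elliptic curve $E'$, and put
$$E=E'/G,\qquad P=(E'\times\mathbb P^3)/G,\qquad X=(E'\times S)/G\subset P .$$
The action is free. So $X$ is smooth, $\omega_X$ is trivial and $h^1(\mathcal O_X)=1$.

The two generators are unitary, act irreducibly, and have commutator $\pm i$. By [NS], the bundle $p\colon P\to E$ is therefore $\mathbb P(V)$ for a stable bundle $V$ of rank 4 and degree $\equiv\pm1$ modulo 4. Interchanging the generators changes the sign, so we may assume $\deg V=7$. Then $h^0(V)=7$.

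Let $H$ be the tautological class. Since $H^4=7$, it pulls back to $L\boxtimes\mathcal O(1)$ on $E'\times\mathbb P^3$, with $\deg L=28$.

For each $D\in\operatorname{Pic}^2E$ the stable bundle $V^*(D)$ has degree 1. So there is a unique nonzero map $V\to\mathcal O(D)$ up to scalars, and by stability it is onto. It defines a section $s_D\subset P$ with $H\cdot s_D=2$, and every section of degree 2 arises in this way.

**(6.2) Lemma.** *A subscheme $Z\subset P$ of length 2 which is not separated by $|H|$ lies on some $s_D$.*

*Proof.* The subsheaf $V'=p_*\mathcal I_Z(H)\subset V$ has colength 2, and $h^0(V')>5=\chi(V')$. By duality there is a nonzero map $V'\to\mathcal O_E$. Choose an effective divisor $D$ of degree 2 with $V(-D)\subset V'$. The map extends to $V\to\mathcal O(D)$, which is onto. Hence $V/V'\cong\mathcal O(D)|_D$, and $Z\subset\mathbb P(V/V')\subset s_D$. ∎

**(6.3) Theorem.** *There is a smooth threefold of degree 21 in $\mathbb P^6$ with trivial canonical bundle and irregularity 1.*

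*Proof.* The preimage of $s_D$ in $E'\times\mathbb P^3$ is the graph of a $G$-equivariant map $u_D\colon E'\to\mathbb P^3$ with
$$\deg u_D^*\mathcal O(1)=16\cdot2-28=4 .$$
In particular $X\cdot s_D=4\cdot4/16=1$.

The translations of $E'$ act on $P$ and permute the sections $s_D$. They do so nontrivially, because $u_D$ is not constant. As these sections are parametrized by the curve $\operatorname{Pic}^2E$, the action on them is transitive. So all maps $u_D$ have the same image $C\subset\mathbb P^3$.

The irreducible curve $C$ is $G$-invariant, so it lies in no plane. It is therefore not contained in $\{F_1=0\}$, nor in the general member $S$ of the pencil. Thus $X$ meets each $s_D$ in a single reduced point. By (6.2), $|H|$ embeds $X$ in $\mathbb P^6$. The degree is $H^3\cdot X=3\cdot28\cdot4/16=21$. ∎

## Appendix

**A1. The form $\nu$ of (4.1).** For $x\equiv af_1+bq+ce_1+df_2$ modulo $H$ we have
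$$\nu=10(a+b)^2+\big[5a^2+5(a-c)^2\big]+\big[10b^2+4(b-c)^2\big]+\big[15d^2+5(c-d)^2\big]+15c^2+5(a-d)^2 .$$
Assume $0<\nu\le29$.

* If $c\ne0$, the three brackets are at least $5,4,5$, and $15c^2\ge15$. Equality forces $c=\pm1$ and $a=b=d=0$. This gives $\pm e_1$.
* If $c=0$ and $d\ne0$, then $20d^2+5a^2+5(a-d)^2\ge25$. So $b=0$, then $a=0$, and $d=\pm1$. This gives $\pm f_2$.
* If $c=d=0$, then $\nu=10(a+b)^2+15a^2+14b^2$. This gives $\pm f_1$, $\pm q$ and $\pm(f_1-q)=\pm e_2$.

**A2. The form $N$ of (5.1).** We have
$$N=2\alpha^2+(\alpha-\beta)^2+2\beta^2+(\beta+2\gamma)^2+4\gamma^2 .$$
So $N\le15$ implies $|\gamma|\le1$ and $|\alpha|,|\beta|\le2$. The nonzero solutions, up to sign, are listed below with $\mu=3\alpha+\beta+8\gamma$. A star marks those with $\mu^2\ge15(N-4)$.

| type | $N$ | $\mu$ | type | $N$ | $\mu$ |
|---|---|---|---|---|---|
| $(1,0,0)^*$ | 3 | 3 | $(0,0,1)^*$ | 8 | 8 |
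| $(0,1,0)^*$ | 4 | 1 | $(0,-1,1)$ | 8 | 7 |
| $(1,1,0)^*$ | 5 | 4 | $(-1,-1,1)$ | 9 | 4 |
| $(1,-1,0)$ | 9 | 2 | $(1,0,1)^*$ | 11 | 11 |
| $(2,0,0)$ | 12 | 6 | $(-1,0,1)$ | 11 | 5 |
| $(2,1,0)$ | 12 | 7 | $(1,-1,1)$ | 13 | 10 |
| $(1,2,0)$ | 15 | 5 | $(-1,-2,1)$ | 15 | 3 |

## References

[ADHPR] A. Aure, W. Decker, K. Hulek, S. Popescu, K. Ranestad, *The geometry of bielliptic surfaces in $\mathbb P^4$*, Internat. J. Math. **4** (1993) 873–902.

[Ca] F. Catanese, *Canonical surfaces of higher degree*, arXiv:1602.01514.

[CFHR] F. Catanese, M. Franciosi, K. Hulek, M. Reid, *Embeddings of curves and surfaces*, Nagoya Math. J. **154** (1999) 185–220.

[FL] M. L. Fania, E. L. Livorni, *Degree nine manifolds of dimension greater than or equal to 3*, Math. Nachr. **169** (1994) 117–134.

[Hu] D. Huybrechts, *Lectures on K3 Surfaces*, Cambridge University Press, 2016.

[I] P. Ionescu, *Embedded projective varieties of small invariants*, Lecture Notes in Math. **1056** (1984) 142–186.

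[Ka] A. Kanazawa, *Chern bounds and tangent geometry of polarized Calabi–Yau threefolds*, arXiv:2609.17513.

[KK1] G. Kapustka, M. Kapustka, *Calabi–Yau threefolds in $\mathbb P^6$*, arXiv:1306.5628.

[KK2] G. Kapustka, M. Kapustka, *Tonoli's Calabi–Yau threefolds revisited*, arXiv:1310.0774.

[KK3] G. Kapustka, M. Kapustka, *Bilinkage in codimension 3 and canonical surfaces of degree 18 in $\mathbb P^5$*, Ann. Sc. Norm. Super. Pisa (5) **16** (2016) 767–787.

[KN] Y. Kawamata, Y. Namikawa, *Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi–Yau varieties*, Invent. Math. **118** (1994) 395–409.

[L] N.-H. Lee, *Calabi–Yau construction by smoothing normal crossing varieties*, Internat. J. Math. **21** (2010); numbering as in arXiv:math/0604596.

[M] D. R. Morrison, *On K3 surfaces with large Picard number*, Invent. Math. **75** (1984) 105–121.

[NS] M. S. Narasimhan, C. S. Seshadri, *Stable and unitary vector bundles on a compact Riemann surface*, Ann. of Math. **82** (1965) 540–567.

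[S] F. Serrano, *Divisors of bielliptic surfaces and embeddings in $\mathbb P^4$*, Math. Z. **203** (1990) 527–533.

[T] F. Tonoli, *Construction of Calabi–Yau 3-folds in $\mathbb P^6$*, J. Algebraic Geom. **13** (2004) 209–232.

[W] C. Walter, *Pfaffian subschemes*, J. Algebraic Geom. **5** (1996) 671–704.
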